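\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title{Plane wave instability under nonlinear Schr\"odinger evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonlinear Schr\"odinger equations on the two-dimensional torus with a polynomial nonlinearity of either sign and a Fourier multiplier decaying like a power. Normal form theory shows that their plane waves and their zero solution are typically stable for very long times in $H^s$ with large $s$. We prove that none of them is stable for all times: for every $s>1$, every plane wave, including zero, has arbitrarily small $H^s$ perturbations whose $H^s$ norm becomes arbitrarily large. For the cubic equation this settles the case left open by Hani, who treated $0<s<1$. We also show that the instability time is polynomial in the size of the perturbation. Hence the high regularity assumed in the known stability theorems cannot be dispensed with. The perturbation consists of short \emph{carrier waves}, which perform the energy cascade, and a few weak \emph{control waves}, each of which corrects the frequency of one carrier. Together they form a resonance invariant spectrum, which is preserved up to a small tail in the Wiener algebra.
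\end{abstract}

\section{Introduction}

Physically, this paper concerns the fate of a monochromatic wave in a dispersive nonlinear medium after a very weak and very smooth disturbance. Mathematically, it concerns the equation
\begin{equation}
\ii\partial_t u=-\Delta u+\mathcal{V}u+f(|u|^2)u,\qquad x\in\T^2=(\mathbb{R}/2\pi\Z)^2,\label{nls}
\end{equation}
where (i) $u=\sum_{k\in\Z^2}u_k(t)\ee^{\ii k\cdot x}$ is complex valued; (ii) $f$ is a non-constant real polynomial, normalized by $f(0)=0$; (iii) $(\mathcal Vu)_k=V_ku_k$, with real numbers $V_k$ such that
\begin{equation}
|V_k|\le C\langle k\rangle^{-\beta}\ \text{ for some }0<\beta\le2,\qquad \langle k\rangle=(1+|k|^2)^{1/2}.\label{beta}
\end{equation}
The main example is the cubic equation, for which $f(y)=\pm y$, $\mathcal V=0$ and $\beta=2$. We use the Sobolev and Wiener norms
\[
\|u\|_{H^s}^2=\sum\langle k\rangle^{2s}|u_k|^2,\qquad \|u\|_{\ell^1}=\sum|u_k| ,
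\]
and the same notation for sequences. Smooth data give a unique smooth solution, which continues as long as its $\ell^1$ norm is bounded. The mass $\sum|u_k|^2$ is conserved.

The datum $A\ee^{\ii n\cdot x}$, with $A\in\mathbb C$ and $n\in\Z^2$, generates a \emph{plane wave}, that is, a solution which only rotates in phase. We count $A=0$ among the plane waves. The following notion is due to Hani \cite{Hani}.

\begin{definition}[strong instability]
A datum $\varphi$ is \emph{strongly unstable in $H^s$} if for all $\delta,K>0$ there is a smooth solution of (\ref{nls}) on some interval $[0,T]$ with
\[
\|u(0)-\varphi\|_{H^s}<\delta,\qquad\|u(T)\|_{H^s}>K .
\]
\end{definition}

Such growth expresses a transfer of energy to short waves, a subject put forward by Bourgain \cite{Bourgain}. When $\mathcal V=0$, the zero datum is strongly unstable for all $s>1$. This was proved in \cite{CKSTT} for the cubic equation and in \cite{GHP} for higher powers; see \cite{GK} for time estimates. Recently Chen \cite{Chen} constructed arbitrarily small solutions of the defocusing cubic equation whose $H^s$ norm tends to infinity.

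Less is known away from this completely resonant situation. Hani \cite{Hani} proved strong instability of the plane waves of the defocusing cubic equation for $0<s<1$, and expressed the belief that the restriction on $s$ is technical. The same restriction appears for finite-gap tori in \cite{GHHMP}, where the case $s>1$ is discussed as an open problem. For $s>1$ that paper obtains growth by a large factor from data which are close to the torus only in $L^2$; see \cite{GS} for related results near plane waves. For $\mathcal V\ne0$, growth by a large factor is proved in \cite{Guardia} (see also \cite{Giuliani}), and the data can be taken small in $H^s$ when $V_k$ decays fast enough in comparison with $s$.

In the remaining cases the known results point towards stability. For every $r$, for $s\ge s_0(r)$ and for almost every mass in the linearly stable range, an $H^s$ perturbation of size $\varepsilon$ of a plane wave of the cubic equation remains $O(\varepsilon)$ for times $\varepsilon^{-r}$, \cite{FGL}. The same holds for the zero solution and almost every random decaying multiplier, \cite{BG}. Our first theorem shows that this stability always ends.

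\begin{theorem}[instability of plane waves]\label{T1}
Let $f$ and $\mathcal V$ be as in (i)--(iii), and let $s>1$. Then every plane wave $A\ee^{\ii n\cdot x}$, including zero, is strongly unstable in $H^s$. Moreover, the unstable solution can be chosen so that
\begin{equation}
\inf_{\theta}\|u(t)-\ee^{\ii\theta}A\ee^{\ii n\cdot x}\|_{\ell^1}<\delta,\qquad0\le t\le T.\label{wien}
\end{equation}
\end{theorem}

No smallness, genericity or arithmetic condition is imposed on $A$ or $\mathcal V$. By (\ref{wien}), the wave remains uniformly close to the original one, up to a phase, while its $H^s$ norm grows.

In the generic situation, which is the one covered by \cite{FGL} and \cite{BG}, we can also bound the time of instability.

\begin{theorem}[instability time]\label{T2}
(a) Let $n\in\Z^2$. For all $\rho>0$ outside a countable set, and all $s>1$ and $M>1$, there is $C$ with the following property. For every small $\varepsilon>0$ there are $T\le C\varepsilon^{-2-4s/\beta}$ and a smooth solution of mass $\rho$ on $[0,T]$ such that
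\[
\|u(0)-\sqrt\rho\,\ee^{\ii n\cdot x}\|_{H^s}\le\varepsilon,\qquad\|u(T)-u_n(T)\ee^{\ii n\cdot x}\|_{H^s}\ge M\varepsilon .
\]
(b) Let $f'(0)\neq0$, and let the numbers $V_k$, $k\in\Z^2$, be linearly independent over $\mathbb Q$. For all $s>1$ and $M>1$ there is $C$ such that, for every small $\varepsilon>0$, some smooth solution satisfies
\[
\|u(0)\|_{H^s}\le\varepsilon,\qquad\|u(T)\|_{H^s}\ge M\varepsilon,\qquad0<T\le C\varepsilon^{-2-8s/\beta}.
\]
\end{theorem}

For the cubic equation the time in (a) is $C\varepsilon^{-2-2s}$. The assumption on $\mathcal V$ in (b) holds almost surely when the $V_k$ are independent with continuous laws, as in \cite{BG}.

It is natural to ask whether the threshold $s_0(r)$ is only an artifact of the normal form proofs. Bernier and Gr\'ebert \cite{BeG} did remove it for a special class of non-decaying multipliers. Theorem \ref{T2} shows at once that this is impossible in the standard settings.

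\begin{corollary}[necessity of high regularity]
Let $s>1$. Suppose that in the setting of Theorem \ref{T2} all smooth $H^s$ perturbations of small size $\varepsilon$ remain $O(\varepsilon)$, modulo phase, for times of order $\varepsilon^{-r}$. Then $r\le2+4s/\beta$ in case (a) and $r\le2+8s/\beta$ in case (b). In particular, $s_0(r)$ must grow at least linearly in $r$.
\end{corollary}

The proofs rest on the principle of Babin and Figotin \cite{BF}. If a finite spectrum is \emph{resonance invariant}, then a wave concentrated on it keeps this form up to a tail which is small in the Wiener norm, and its amplitudes obey a time averaged system. In \cite{BF} the resonances inside the spectrum are prescribed by the dispersion relation. Here the dispersion relation does not provide the resonances we need, so we enlarge the spectrum by modes whose only purpose is to create them. This tuning is the new step.

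The other ingredients are borrowed. The cascade in the averaged system is that of \cite{CKSTT}. The reduction near a plane wave follows \cite{FGL}, and averaging by Birkhoff normal forms in $\ell^1$ is used in \cite{GK,GHHMP}. The use of amplitudes to adjust frequencies is standard in KAM theory, \cite{KP}, as is the dependence of frequency corrections on lattice directions, \cite{EK}.

Section 2 explains the obstruction and its remedy informally. Section 3 states the conditions under which we work and constructs the spectrum, and Section 4 verifies the conditions for (\ref{nls}). In Section 5 we average the equation. In Section 6 we tune the carriers and prove that the spectrum is preserved. Section 7 passes to the minimal system and completes the proofs.

\section{Preliminary discussion and examples}

This section is heuristic and is not used in the proofs.

\subsection{Detuning of four-wave resonances}

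For $\mathcal V=0$ and zero background, four modes are resonant when their wavevectors form a rectangle. The cascade of \cite{CKSTT} runs along a chain of rectangles, dilated by a large factor $N$. Smallness in $H^s$ forces amplitudes $a\lesssim N^{-s}$, and the cascade then takes a time of order $a^{-2}$.

Around a plane wave of mass $\rho$ of the defocusing cubic equation the frequencies are
\[
\omega_k=\sqrt{|k|^4+2\rho|k|^2}=|k|^2+\rho-\frac{\rho^2}{2|k|^2}+\dots
\]
The rectangles are therefore detuned by about $N^{-2}$. This is negligible on the time scale $N^{2s}$ only if $s<1$, which is the obstruction identified in \cite{Hani,GHHMP}. A multiplier produces in the same way a detuning of order $N^{-\beta}$.

\subsection{The effect of a weak grating}

Consider a short wave $\ee^{\ii k\cdot x}$ in the potential $2w\cos(m\cdot x-\Omega t)$ with small $w$. Second order perturbation theory shifts its frequency by
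\[
w^2\,\frac{2|m|^2}{(\Omega-2k\cdot m)^2-|m|^4}.
\]
For fixed $m$ and $|k|\sim N$ this is $O(w^2N^{-2})$ unless $k$ is perpendicular to $m$. In the perpendicular case it is of order $w^2$, however large $N$ is. Thus a grating acts on the short waves of one direction and almost ignores the others.

A small mode $m$ beating against the background creates such a grating. We use one for each carrier. To compensate a detuning $N^{-2}$ we need $w\sim N^{-1}$. Since $m$ does not grow with $N$, the control modes are small in \emph{every} Sobolev norm.

\section{Conditions and definitions}

We work with sequences $z=(z_k)_{k\in\mathcal L}$ in two cases, where $D$ is a large integer:
\[
\text{Case I (plane wave): }\mathcal L=D\Z^2\setminus\{0\};\qquad\text{Case II (zero): }\mathcal L=D\Z^2 .
\]
The evolution is
\begin{equation}
\ii\dot z_k=\frac{\partial H}{\partial\bar z_k},\qquad H=H_2+\sum_{p\ge3}H_p,\qquad H_2=\sum\omega_k|z_k|^2.\label{ham}
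\end{equation}
We write $X_F=(-\ii\,\partial F/\partial\bar z_k)_k$ and
$\{F,G\}=\ii\sum_k(\partial_{\bar z_k}F\,\partial_{z_k}G-\partial_{z_k}F\,\partial_{\bar z_k}G)$, so that $\dot F=\{F,H\}$.

\subsection{Linear part}

Put $\Omega_m=\omega_m$ in Case I and $\Omega_m=\omega_m-\omega_0$ in Case II.

\begin{condition}[linear part]\label{Clin}
The frequencies are real and
\[
\omega_k=|k|^2+\gamma+\mu_k,\qquad|\mu_k|\le C_\mu\langle k\rangle^{-\beta},\qquad C_\mu\ge1 .
\]
The limit of $\Omega_m-|m|^2$ as $|m|\to\infty$ is not zero.
\end{condition}

\subsection{Nonlinear part}

Let $z_k^+=z_k$ and $z_k^-=\bar z_k$. To a monomial $Y=z_{k_1}^{\sigma_1}\cdots z_{k_p}^{\sigma_p}$ we attach its \emph{momentum} $\sum\sigma_ik_i$, its \emph{charge} $\sum\sigma_i$, its \emph{defect} $\sum\sigma_i|k_i|^2$ and its \emph{interaction phase}
\[
\phi(Y)=\sum\sigma_i\omega_{k_i}.
\]
Its charge on a set of modes is the sum of those $\sigma_i$ for which $k_i$ is in the set. We call $Y$ \emph{admissible} if its momentum vanishes and, in Case II, its charge vanishes too.

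Let $\mathcal P_p$ be the space of real valued sums of admissible monomials of degree $p$ with bounded coefficients, and let $\|P\|$ be the supremum of the moduli of the coefficients. Young's inequality gives, for $P\in\mathcal P_p$ and $s'\ge0$,
\begin{equation}
\|X_P(z)\|_{\ell^1}\le C^p\|P\|\|z\|_{\ell^1}^{p-1},\qquad
\|X_P(z)\|_{H^{s'}}\le p^{s'}C^p\|P\|\|z\|_{\ell^1}^{p-2}\|z\|_{H^{s'}},\label{young}
\end{equation}
together with the multilinear versions of these bounds. Also $\{\mathcal P_p,\mathcal P_{p'}\}\subset\mathcal P_{p+p'-2}$, because the contracted index is determined by the momentum.

\begin{condition}[nonlinearity]\label{Cnon}
$H_p\in\mathcal P_p$ and $\|H_p\|\le C^p$ for all $p\ge3$.
\end{condition}

\subsection{Resonance invariant spectrum}

Let $S\subset\mathcal L$ be a finite set of vectors of different lengths. The \emph{shell} of $m\in S$ is $\{k\in\mathcal L:|k|=|m|\}$.

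\begin{definition}[resonant monomial]
An admissible monomial is \emph{$S$-resonant} if its charge, its defect, and its charge on the shell of each $m\in S$ all vanish.
\end{definition}

\begin{condition}[non-resonance of order $L$]\label{Cres}
For every such $S$ there is $c>0$ such that $|\phi(Y)|\ge c$ for all admissible monomials $Y$ of degree at most $L$ which are not $S$-resonant.
\end{condition}

For $k\in\Z^2$ let $\Gamma(k)$ be the set of triples in $(\Z^2)^3$ with
\[
k_1-k_2+k_3=k,\qquad|k_1|^2-|k_2|^2+|k_3|^2=|k|^2 .
\]
A finite set $\Lambda_0$ is \emph{closed} if $\Gamma(k)\cap\Lambda_0^3\ne\emptyset$ implies $k\in\Lambda_0$. On a closed set we consider the \emph{minimal interaction system}
\begin{equation}
\ii y_k'=\mathcal T_k(y):=\sum_{\Gamma(k)\cap\Lambda_0^3}y_{k_1}\bar y_{k_2}y_{k_3},\qquad k\in\Lambda_0 .\label{min}
\end{equation}
It conserves $\sum|y_k|^2$. Up to complex conjugation and a common phase factor, it is the resonant system of \cite{CKSTT}. The following statement combines the frequency set and the toy model orbit of \cite[Section 2]{CKSTT}; see also \cite[Section 2]{Hani}. It is the only result on growth that we quote.

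\begin{proposition}[cascade, \cite{CKSTT}]\label{Pcas}
For all $s>1$ and $M>0$ there are a closed set $\Lambda_0\subset\Z^2$, a time $T_0>0$ and a solution of (\ref{min}) with
\begin{equation}
\sum|k|^{2s}|y_k(0)|^2=1,\qquad\sum|k|^{2s}|y_k(T_0)|^2>M^2 .\label{cas}
\end{equation}
\end{proposition}

We may assume that $\Lambda_0\subset D\Z^2\setminus\{0\}$ and that any two different $k,k'\in\Lambda_0$ satisfy
\begin{equation}
\det(k,k')\ne0,\qquad k\cdot k'\ne0,\qquad k\cdot(k-k')\ne0 .\label{gen}
\end{equation}
Indeed, closedness and the system (\ref{min}) are invariant under translations and dilations of $\Lambda_0$. After a translation, each expression in (\ref{gen}) is a nonzero polynomial in the translation vector. We translate by a small rational vector which avoids the zeros of these polynomials, and then dilate by $D$ times its denominator. The ratio of the two sums in (\ref{cas}) changes arbitrarily little. The normalization is restored by the scaling $y\mapsto cy(c^2t)$.

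Write $\Lambda_0=\{\xi_1,\dots,\xi_J\}$. The \emph{carriers} are the points of $\Lambda=N\Lambda_0$, where $N$ is a large integer. The \emph{control modes} are
\[
m_i=Q_i\xi_i^\perp,\qquad i=1,\dots,J,
\]
where $\perp$ denotes rotation by a right angle. In Case II we add the control mode $m_0=0$. From now on $S$ is the set of control modes. We choose the integers $Q_1<Q_2<\dots$ successively, so large that:
\begin{enumerate}
\item[(S1)] $Q_i>2|m_j|^2$ for $j<i$;
\item[(S2)] $(m_i-m_j)\cdot\xi_l\neq0$ for $1\le j<i\le J$ and all $l$;
\item[(S3)] the numbers $\Omega_{m_i}^2-|m_i|^4$, $1\le i\le J$, are nonzero and have the same sign.
\end{enumerate}
Property (S2) can be achieved because, by (\ref{gen}), $m_i\cdot\xi_l=0$ only for $l=i$. Property (S3) follows from Condition \ref{Clin}. \emph{The set $S$ does not depend on $N$.}

The modes outside $S\cup\Lambda$ form the \emph{tail}. We write $I_m=|z_m|^2$ for $m\in S$ and call these quantities the \emph{actions}. The next lemma is the form of resonance invariance that we need.

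\begin{lemma}[resonance invariance]\label{Linv}
Let $N>2\max_S|m|^2$, and let $Y$ be $S$-resonant.
\begin{enumerate}
\item[(i)] If $Y$ has no tail factor, it is a product of actions and of a monomial in the carriers with zero momentum, charge and defect.
\item[(ii)] If $Y$ has exactly one tail factor, it has at least five carrier factors.
\item[(iii)] If $Y$ has exactly two tail factors, then either it has at least two carrier factors, or it is $|z_j|^2$ times a product of actions.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a factor \emph{inner} if its index lies on the shell of a control mode, and \emph{outer} otherwise. Carriers are outer. The inner factors have total charge and defect zero, and hence so do the outer ones. In particular the number of outer factors is even.

Since the charge on each shell vanishes, the momentum of the inner factors equals $\sum\sigma(j-m(j))$. Here the sum is over the inner tail factors $z_j^\sigma$, and $m(j)\ne j$ is the control mode with $|m(j)|=|j|$. If there is no inner tail factor, the inner factors form a product of actions. This proves (i).

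We shall use the following fact, which holds because $|w|^2=-2k\cdot w$:
\begin{equation}
k\in Q\Z^2,\quad w\in\Z^2\setminus\{0\},\quad|k+w|=|k|\quad\Longrightarrow\quad|w|^2\ge2Q.\label{chord}
\end{equation}

(ii) The tail factor cannot be inner, since $0<|j-m(j)|<N$, whereas the carriers have momentum in $N\Z^2$. So it is outer, and the number of carrier factors is odd. If this number is one, the tail index equals the carrier index. If it is three, the tail index lies in $\Lambda$, because $\Lambda$ is closed. Both are impossible.

(iii) Suppose there is exactly one carrier factor, with index $k$. Then one tail factor is inner, with index $j$, and the other is outer, with index $k'$. We have $|k'|=|k|$ and $k'-k=\pm(j-m(j))$. By (\ref{chord}), $2N\le4|m(j)|^2$, a contradiction.

Suppose there is no carrier factor. If both tail factors are outer, their signs are opposite and their indices are equal, as asserted. Otherwise both are inner, and
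\[
\sigma(j-m(j))+\sigma'(j'-m(j'))=0 .
\]
Different shells are excluded by (S1) and (\ref{chord}), applied to the larger control mode. On the same shell, $\sigma=\sigma'$ would give $j+j'=2m(j)$ and so $j=m(j)$, which is false. Hence $\sigma=-\sigma'$ and $j=j'$, and the remaining factors form a product of actions.
\end{proof}

\section{Reduction to a standard framework}

Equation (\ref{nls}) has the Hamiltonian
\[
\sum(|k|^2+V_k)|u_k|^2+\overline{\int}F(|u|^2),\qquad F'=f,\quad F(0)=0,
\]
where $\overline{\int}$ is the mean over $\T^2$. Functions with Fourier support in $D\Z^2$ form an invariant subspace, and we restrict the equation to it. We put $\|V\|=\sup|V_k|$.

\subsection{Small solutions}

Under the assumptions of Theorem \ref{T2}(b) we take $z_k=u_k$. This is Case II, with $\omega_k=|k|^2+V_k$ and $\gamma=0$. The terms of odd degree vanish, and
\begin{equation}
H_4=\frac g2\,\overline{\int}|u|^4,\qquad g=f'(0)\ne0,\qquad H_6=\frac{f''(0)}6\,\overline{\int}|u|^6 .\label{HII}
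\end{equation}
Conditions \ref{Clin} and \ref{Cnon} hold, since $\Omega_m-|m|^2\to-V_0\ne0$.

\subsection{Solutions near a plane wave}

The substitution $u=\ee^{\ii(n\cdot x-|n|^2t)}\tilde u(t,x-2nt)$ replaces $V_k$ by $V_{k+n}$. It preserves (\ref{beta}) and the Wiener norm, and changes $H^s$ norms by bounded factors. We may therefore take $n=0$.

Fix the mass $\rho>0$. As in \cite{FGL}, write
\[
u=\ee^{\ii\theta}(\alpha+v),\qquad v=\sum_{k\in\mathcal L}v_k\ee^{\ii k\cdot x},\qquad\alpha=\sqrt{\rho-\mathcal N},\qquad\mathcal N=\sum|v_k|^2 .
\]
By phase invariance, $v$ obeys the Hamiltonian system obtained by substituting $\alpha+v$ for $u$ in the Hamiltonian, and $\theta$ is recovered by a quadrature. With $X=v+\bar v$ we have
\[
|u|^2=\rho+(\alpha X+|v|^2-\mathcal N),
\]
and the expression in parentheses has mean zero. We expand $F$ at $\rho$. Below, the derivatives of $f$ are evaluated at $\rho$, and $\kappa=\rho f'$. Up to a constant,
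\begin{align}
H_2&=\sum(|k|^2+V_k-V_0)|v_k|^2+\frac\kappa2\,\overline{\int}X^2,\notag\\
H_3&=h\,\overline{\int}X|v|^2+\frac{\rho^{3/2}f''}6\,\overline{\int}(v^3+\bar v^3),\label{H3}\\
H_4&=\frac g2\,\overline{\int}|v|^4+g'\mathcal N^2+(\text{terms of nonzero charge in }v),\label{H4}
\end{align}
where
\[
h=\sqrt\rho\,\big(f'+\tfrac12\rho f''\big),\qquad g=f'+2\rho f''+\tfrac12\rho^2f''',\qquad g'=-\tfrac32f'-\rho f'' .
\]
Inspection of the leading coefficients shows that $h/\sqrt\rho$ and $g$ are nonzero polynomials in $\rho$, and that $\kappa$ is a non-constant one. We exclude the finitely many $\rho$ for which $h=0$, $g=0$ or $\kappa=V_0$.

To diagonalize $H_2$, put
\[
e_k=|k|^2+\tfrac12(V_k+V_{-k})-V_0,\qquad\nu_k=\Big(\frac{e_k}{e_k+2\kappa}\Big)^{1/4}.
\]
For large $D$ we have $e_k>4|\kappa|$ on $\mathcal L$, so that $\frac12\le\nu_k\le2$. The symplectic change of variables
\begin{equation}
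v_k=\tfrac12(\nu_k+\nu_k^{-1})z_k+\tfrac12(\nu_k-\nu_k^{-1})\bar z_{-k}\label{bog}
\end{equation}
changes the $\ell^1$ and $H^s$ norms by a factor of at most $2$. It brings $H_2$ to the form (\ref{ham}), with
\begin{equation}
\omega_k=\tfrac12(V_k-V_{-k})+\sqrt{e_k(e_k+2\kappa)} .\label{om}
\end{equation}
We note that
\begin{equation}
X_k=\nu_k(z_k+\bar z_{-k}),\qquad\nu_k=1+O(|k|^{-2}),\label{Xk}
\end{equation}
where $X_k$ is the $k$-th Fourier coefficient of $X$.

This is Case I. Condition \ref{Clin} holds with $\gamma=\kappa-V_0\ne0$. Condition \ref{Cnon} holds because the Hamiltonian is built from $\mathcal N$, from means of products of $v$ and $\bar v$, and from the convergent power series of $\alpha$ in $\mathcal N$.

\subsection{Genericity of the non-resonance condition}

\begin{lemma}[non-resonance]\label{Lnr}
In Case II, and in Case I for all $\rho$ outside a countable set, Condition \ref{Cres} holds for each $L$ provided $D$ is large enough.
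\end{lemma}

\begin{proof}
We have $|\omega_k-|k|^2|\le C_0:=3\|V\|+2|\kappa|$, with $\kappa=0$ in Case II. Take $D^2>LC_0+2\|V\|+1$. A nonzero defect is a multiple of $D^2$, so it gives $|\phi(Y)|\ge1$.

If the condition fails, there is therefore a sequence of admissible monomials of degree at most $L$ which are not $S$-resonant, have zero defect, and have phases tending to zero. After passing to a subsequence, the degree and the signs are constant, and each index is either constant or tends to infinity. Let $n_\infty$ be the sum of the signs of the indices which tend to infinity. Then
\begin{equation}
\sum_{k_i\text{ constant}}\sigma_i(\omega_{k_i}-|k_i|^2)+n_\infty\gamma=0 .\label{lim}
\end{equation}

In Case II this reads $\sum\sigma_iV_{k_i}=0$. By rational independence, the constant indices have zero charge on every single mode. So the charges on the shells of $S$ eventually vanish and the monomials are $S$-resonant, a contradiction.

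In Case I, by (\ref{om}), the left side of (\ref{lim}) has the form
\[
\sum_en_e\sqrt{e(e+2\kappa)}+n_\infty\kappa+c ,
\]
where $n_e$ is the charge of the constant indices with $e_{k_i}=e$, and $c$ does not depend on $\kappa$. Regard this as an analytic function of $\kappa$. It vanishes identically only if all $n_e$ and $n_\infty$ are zero. Indeed, for the smallest $e$ with $n_e\ne0$ its derivative would be unbounded as $\kappa\downarrow-e/2$, and if there is no such $e$ the function is affine with slope $n_\infty$.

Only countably many such functions arise from all finite strings of signs and of vectors $k\in\Z^2$ with $e_k>0$. We exclude those $\rho$ for which $\kappa$ is a zero of one of them that does not vanish identically. This is a countable set, independent of $L$, $D$ and $S$.

For the remaining $\rho$, (\ref{lim}) forces $n_\infty=0$ and $n_e=0$ for all $e$. Since $D^2>2\|V\|$, the equality $e_k=e_{k'}$ implies $|k|=|k'|$ on $\mathcal L$. So the total charge and the charges on the shells of $S$ eventually vanish, which is again a contradiction.
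\end{proof}

We now fix the parameters. Let $q=1$ in Case I and $q=2$ in Case II. Given $s$ and $M$, choose an integer
\begin{equation}
L\ge5(1+2qs/\beta),\label{L}
\end{equation}
then $D$, then $\Lambda_0$, and then $S$. From here on, constants may depend on all these choices but not on $N$, and $o(1)$ refers to $N\to\infty$.

\section{Averaged evolution equation}

Let $\Pi$ denote the operation of keeping only the $S$-resonant monomials.

\begin{theorem}[averaging]\label{Tav}
There is an analytic symplectic diffeomorphism $\Phi$ between neighborhoods of zero in $\ell^1$, independent of $N$, such that
\[
H\circ\Phi=H_2+Z+R,\qquad Z=\Pi Z\in\mathcal P_4+\dots+\mathcal P_L,\qquad\|X_R(z)\|_{\ell^1}\le C\|z\|_{\ell^1}^L .
\]
For every $s'\ge0$,
\begin{equation}
\|\Phi^{\pm1}(z)-z\|_{H^{s'}}\le C_{s'}\|z\|_{\ell^1}\|z\|_{H^{s'}},\label{tame}
\end{equation}
and the same bound holds with $\ell^1$ in place of $H^{s'}$.
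\end{theorem}

\begin{proof}
Suppose that the terms of degree less than $p\le L$ are already resonant, and let $P$ be the non-resonant part of the term of degree $p$. Replace each term $cY$ of $P$ by $\ii cY/\phi(Y)$. By Condition \ref{Cres} this defines $\chi_p\in\mathcal P_p$, and $\{H_2,\chi_p\}=-P$.

By (\ref{young}), the flow $\Psi^t$ of $\chi_p$ exists for $|t|\le1$ near zero in $\ell^1$. It is analytic and symplectic, and Gronwall's inequality gives (\ref{tame}) for it. On rapidly decaying sequences,
\[
H\circ\Psi^1=H_2+(H-H_2)\circ\Psi^1-\int_0^1P\circ\Psi^t\,dt .
\]
The vector field of $G\circ\Psi^t$ is $(D\Psi^t)^{-1}X_G\circ\Psi^t$. Hence the last two terms have a vector field which is analytic near zero in $\ell^1$. Their Taylor terms are finite sums of iterated brackets, so they belong to the classes $\mathcal P_{p'}$. The terms of degree less than $p$ are unchanged, and $P$ is removed from degree $p$.

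We do this for $p=3,\dots,L$. No monomial of odd degree is resonant. The remainder has an analytic vector field which vanishes to order $L$.
\end{proof}

The construction gives the first terms $Z_p$ of $Z$:
\begin{align}
\text{Case I:}\quad&Z_4=\Pi\big(H_4+\tfrac12\{H_3,\chi_3\}\big);\label{ZI}\\
\text{Case II:}\quad&Z_4=\Pi H_4,\qquad Z_6=\Pi\big(H_6+\tfrac12\{H_4-Z_4,\chi_4\}\big).\label{ZII}
\end{align}
In (\ref{ZII}) we used $\Pi\{Z_4,\chi_4\}=0$, which holds because charges and defects add under brackets.

We record one computation. Let $Y=z_{k_1}^{\sigma_1}\cdots z_{k_p}^{\sigma_p}$ have distinct indices, let $P=cY+\bar c\bar Y$, and let $\chi$ be associated with $P$ as in the proof. Then
\begin{equation}
\tfrac12\{P,\chi\}=-\frac{\ii|c|^2}{\phi(Y)}\{Y,\bar Y\}=-\frac{|c|^2}{\phi(Y)}\sum_i\sigma_i\prod_{l\ne i}|z_{k_l}|^2 .\label{second}
\end{equation}

Let $z_\Lambda$ be the restriction of $z$ to the carriers. By Lemma \ref{Linv}(i), the part of $Z$ without tail factors is
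\begin{equation}
Z^{(0)}=Z_S(I)+\sum_{k\in\Lambda}\lambda_k(I)|z_k|^2+W(I,z_\Lambda)+(\text{terms of degree}\ge6\text{ in }z_\Lambda).\label{Z0}
\end{equation}
Here $W$ is quartic in $z_\Lambda$ and the $\lambda_k$ are real polynomials. All coefficients are bounded uniformly in $N$.

\begin{lemma}[four-wave interaction]\label{LW}
With $g'=0$ in Case II,
\[
W(0,z_\Lambda)=\frac g2\sum_{k\in\Lambda}\sum_{\Gamma(k)\cap\Lambda^3}z_{k_1}\bar z_{k_2}z_{k_3}\bar z_k+g'\Big(\sum_{k\in\Lambda}|z_k|^2\Big)^2
\]
up to a quartic form in $z_\Lambda$ with coefficients $O(N^{-2})$.
\end{lemma}

\begin{proof}
In Case II this follows from (\ref{HII}), with no error. In Case I the term $\Pi H_4$ has the stated form by (\ref{H4}), (\ref{bog}) and (\ref{Xk}).

A contribution of the bracket in (\ref{ZI}) comes from two cubic monomials, each of which contains two carrier factors. Let $k,k'$ be the carrier indices in one of them. Its third index is $\pm(k+k')$ or $\pm(k-k')$, and is nonzero. Up to sign, its defect is one of
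\[
|k|^2+|k'|^2+|k+k'|^2,\qquad2k\cdot k',\qquad2k\cdot(k-k'),\qquad2k'\cdot(k-k'),
\]
where the last two occur only for $k\ne k'$. By (\ref{gen}) this is a nonzero multiple of $N^2$. So the corresponding coefficient of $\chi_3$ is $O(N^{-2})$.
\end{proof}

The next lemma makes the grating effect of Section 2 precise.

\begin{lemma}[frequency shifts]\label{Llam}
There are a polynomial $\lambda_*$ and nonzero numbers $E_1,\dots,E_J$ of one sign, all independent of $N$, such that for $l=1,\dots,J$ and $|I|\le1$
\[
\lambda_{N\xi_l}(I)=\lambda_*(I)+E_l\,I_{m_l}I_0^{\,q-1}+o(1)|I|^q+O(|I|^{q+1}).
\]
The factor $I_0^{\,q-1}$ is absent in Case I.
\end{lemma}

\begin{proof}
Let $k=N\xi_l$.

\emph{Case I.} We compute the coefficient of $I_m|z_k|^2$ in (\ref{ZI}), for $m\in S$. In $H_4$ this coefficient is a fixed polynomial in $\nu_m^{\pm1}$ and $\nu_k^{\pm1}$. So it equals $B_m+O(N^{-2})$, where $B_m$ is independent of $l$ and $N$. We put $\lambda_*=\sum B_mI_m$.

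In the bracket, the factors $z_m,\bar z_m,z_k,\bar z_k$ are divided between two cubic monomials. Neither monomial contains a conjugate pair of them, since its third index would then be $0\notin\mathcal L$. So the two monomials are conjugate to each other, and the one containing $z_k$ is one of
\[
Y_+=z_kz_m\bar z_{k+m},\qquad Y_-=z_k\bar z_m\bar z_{k-m},\qquad z_kz_mz_{-k-m},\qquad z_k\bar z_mz_{m-k}.
\]
The last two have phases of order $N^2$, while
\[
\phi(Y_\pm)=\pm\Omega_m-|m|^2\mp2k\cdot m+o(1).
\]
If $m\neq m_l$, then $|k\cdot m|\ge N$, and all four contributions are $o(1)$.

If $m=m_l$, then $k\cdot m=0$. By (\ref{H3}), (\ref{bog}) and (\ref{Xk}), the coefficient of $Y_\pm$ in $H_3$ is $c_l+o(1)$, where $c_l=2h\nu_{m_l}\ne0$. By (\ref{second}), the monomials $Y_\pm$ contribute $E_l+o(1)$, where
\begin{equation}
E_l=\frac{c_l^2}{\Omega_{m_l}-|m_l|^2}-\frac{c_l^2}{\Omega_{m_l}+|m_l|^2}=\frac{2c_l^2|m_l|^2}{\Omega_{m_l}^2-|m_l|^4}.\label{E}
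\end{equation}

\emph{Case II.} The coefficients of $I_m|z_k|^2$ in $H_4$ and of $I_mI_{m'}|z_k|^2$ in $H_6$ do not depend on $k$. They define $\lambda_*$. It remains to find the coefficient of $I_mI_{m'}|z_k|^2$ in the bracket in (\ref{ZII}).

An admissible quartic monomial which contains a conjugate pair consists of two such pairs, and is therefore resonant. So the two non-resonant monomials in the bracket contain no conjugate pair, and again they must be conjugate to each other. The one containing $z_k$ is
\[
z_kz_m\bar z_{m'}\bar z_{k+m-m'}\quad(m\ne m')\qquad\text{or}\qquad z_k\bar z_m\bar z_{m'}z_{m+m'-k}.
\]
The second has a phase of order $N^2$. The first has coefficient $2g$ in $H_4$, and its phase is
\[
\omega_m-\omega_{m'}-|m-m'|^2-2k\cdot(m-m')+o(1).
\]
By (S2) and (\ref{gen}), $k\cdot(m-m')=0$ only if $\{m,m'\}=\{m_l,0\}$. For the two orderings of this pair the phases are $\pm\Omega_{m_l}-|m_l|^2+o(1)$. Hence (\ref{second}) gives (\ref{E}) with $c_l=2g$, and all other contributions are $o(1)$.

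In both cases (S3) shows that the $E_l$ are nonzero and have the same sign.
\end{proof}

\section{Carrier interaction system}

The amplitudes of the control modes and of the carriers will be of orders $b$ and $a$, where
\begin{equation}
b^{2q}=4C_\mu N^{-\beta},\qquad a=\eta N^{-s},\qquad b\le\eta\le1 .\label{ab}
\end{equation}
All estimates below are uniform in $\eta$. Since $s>1$ and $\beta\le2$, we have $a\le b$ for large $N$. Also $a\ge c\,b^{1+2qs/\beta}$, so (\ref{L}) gives
\begin{equation}
b^L\le Ca^5 .\label{bL}
\end{equation}

\begin{lemma}[tuning]\label{Ltune}
For large $N$ there are actions $I^*$, with $cb^2\le I^*_m\le Cb^2$ for all $m\in S$, and a real number $\gamma_*$ such that
\begin{equation}
\omega_k+\lambda_k(I^*)=|k|^2+\gamma_*\qquad\text{for all }k\in\Lambda .\label{tune}
\end{equation}
\end{lemma}

\begin{proof}
Put $I_{m_l}=b^2x_l/|E_l|$ with $x\in[\frac12,\frac32]^J$, and in Case II put $I_0=b^2$. Let $\sigma$ be the common sign of the $E_l$. By (\ref{ab}), $|\mu_k|\le b^{2q}/4$ on $\Lambda$. So Lemma \ref{Llam} gives
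\[
\mu_{N\xi_l}+\lambda_{N\xi_l}(I)-\lambda_*(I)=\sigma b^{2q}\big(x_l+d_l(x)\big),
\]
where the $d_l$ are continuous and $|d_l|\le\frac14+o(1)\le\frac12$. By Brouwer's theorem, the map $x\mapsto(1-d_l(x))_l$ has a fixed point in the cube. For the corresponding $I^*$, (\ref{tune}) holds with $\gamma_*=\gamma+\lambda_*(I^*)+\sigma b^{2q}$.
\end{proof}

The equality (\ref{tune}) is exact, and this is why $s$ can be arbitrarily large.

Let $y$ be the solution from Proposition \ref{Pcas}. If $g<0$, we replace it by its complex conjugate, so that $\ii y'=\mathrm{sgn}(g)\,\mathcal T(y)$ in either case. Consider the solution $z(t)$ of the system with Hamiltonian $H_2+Z+R$ and initial data
\begin{equation}
z_m(0)=\sqrt{I_m^*}\ \ (m\in S),\qquad z_{N\xi}(0)=a\,y_\xi(0)\ \ (\xi\in\Lambda_0),\qquad\tau(0)=0,\label{data}
\end{equation}
where $\tau$ denotes the tail of $z$. By (\ref{tame}), $\Phi(z(t))$ corresponds to a smooth solution of (\ref{nls}), and this remains so as long as $\|z\|_{\ell^1}$ is small. Put
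\[
T=\frac{T_0}{|g|a^2},\qquad C_y=1+\max_{[0,T_0]}\|y\|_{\ell^1}.
\]

\begin{theorem}[preservation of the spectrum]\label{Tpres}
Let $N$ be large. Suppose that on an interval $[0,T_1]\subset[0,T]$
\begin{equation}
\|z_\Lambda\|_{\ell^1}\le C_ya,\qquad\|\tau\|_{\ell^1}\le a^2,\qquad I_m\le2I_m^*\quad(m\in S).\label{boot}
\end{equation}
Then on the same interval
\begin{equation}
\|\tau\|_{\ell^1}\le Ca^3,\qquad|I_m-I_m^*|\le Ca^3,\label{imp}
\end{equation}
and the carriers satisfy
\begin{equation}
\ii\dot z_k=(|k|^2+\gamma_*)z_k+\frac{\partial W}{\partial\bar z_k}(0,z_\Lambda)+o(1)\,a^3,\qquad k\in\Lambda .\label{car}
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{boot}), $\|z\|_{\ell^1}\le Cb$. So $\|X_R(z)\|_{\ell^1}\le Ca^5$ by (\ref{bL}).

\emph{The tail.} We apply Lemma \ref{Linv} and the multilinear form of (\ref{young}). The Hamiltonian $H_2$ and the terms $|z_j|^2\prod I_m$ of $Z$ only rotate the phases of the tail modes. The contributions of the other terms of $Z$ to $\dot\tau$ are bounded in $\ell^1$ as follows:
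\begin{itemize}
\item by $Ca^5$ for the terms with one tail factor;
\item by $Ca^2\|\tau\|_{\ell^1}$ for the remaining terms with two tail factors;
\item by $C\|\tau\|_{\ell^1}^2\le Ca^2\|\tau\|_{\ell^1}$ for the terms with three or more tail factors.
\end{itemize}
Hence
\[
\|\tau(t)\|_{\ell^1}\le C\int_0^t\big(a^2\|\tau\|_{\ell^1}+a^5\big)\,dt' .
\]
Since $a^2T=T_0/|g|$, Gronwall's inequality gives the first bound in (\ref{imp}).

\emph{The control modes.} The sum of $|z_k|^2$ over the shell of $m$ Poisson commutes with $H_2+Z$, by the definition of resonant monomials. Its time derivative is therefore $O(a^5)$, and it changes by $O(a^3)$ on $[0,T_1]$. It differs from $I_m$ by at most $\|\tau\|_{\ell^1}^2\le a^4$. This gives the second bound in (\ref{imp}).

\emph{The carriers.} By Lemma \ref{Linv} and (\ref{boot}), the terms of $Z$ with tail factors contribute $O(a^5)$ to $\dot z_k$. So do $R$ and the last group of terms in (\ref{Z0}). Replacing $\lambda_k(I)$ by $\lambda_k(I^*)$ produces an error $O(a^4)$, by (\ref{imp}). Replacing $W(I,z_\Lambda)$ by $W(0,z_\Lambda)$ produces an error $O(b^2a^3)$. Now (\ref{tune}) gives (\ref{car}).
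\end{proof}

\section{Reduction to the minimal interaction system}

\begin{theorem}[growth]\label{Tgr}
Let $s>1$ and $M>0$. Assume the hypotheses of Theorem \ref{T2}(b), and put $\rho=0$; or let $\rho>0$ lie outside the countable set excluded in Section 4. There is $C_1\ge8$ with the following property. For all large $N$ and all $\eta\in[b,1]$, equation (\ref{nls}) has a smooth solution on $[0,T]$, with $T\le C_1\eta^{-2}N^{2s}$, such that
\begin{equation}
\|u(0)-\sqrt\rho\|_{H^s}\le C_1b+8\eta,\qquad\|u(T)-u_0(T)\|_{H^s}\ge\frac{M\eta}{8},\label{gr}
\end{equation}
and $\inf_\theta\|u(t)-\ee^{\ii\theta}\sqrt\rho\|_{\ell^1}\le C_1b$ on $[0,T]$. If $\rho>0$, the solution has mass $\rho$.
\end{theorem}

\begin{proof}
On an interval where (\ref{boot}) holds, put
\[
\tilde y_\xi(t')=a^{-1}\ee^{\ii(N^2|\xi|^2+\gamma_*)t}z_{N\xi}(t),\qquad t'=|g|a^2t,\qquad\xi\in\Lambda_0 .
\]
The monomials of $W$ have zero charge and zero defect, so they are unchanged by this rotation. By (\ref{car}) and Lemma \ref{LW},
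\[
\ii\tilde y'=\mathrm{sgn}(g)\,\mathcal T(\tilde y)+\frac{2g'}{|g|}\Big(\sum|\tilde y_\xi|^2\Big)\tilde y+o(1),\qquad\tilde y(0)=y(0).
\]
Without the error term this is a fixed finite system. Its solution is $\ee^{-\ii ct'}y(t')$ for a real constant $c$. Gronwall's inequality on $[0,T_0]$ gives
\begin{equation}
\|\tilde y(t')-\ee^{-\ii ct'}y(t')\|_{\ell^1}=o(1).\label{close}
\end{equation}
For large $N$, the bounds (\ref{imp}) and (\ref{close}) make all three inequalities in (\ref{boot}) strict. They are also strict at $t=0$. By continuity, the solution exists and satisfies (\ref{boot}) and (\ref{close}) on the whole of $[0,T]$.

By (\ref{data}), (\ref{cas}) and (\ref{close}), for large $N$,
\[
\|z(0)\|_{H^s}\le Cb+2\eta,\qquad\|z_\Lambda(T)\|_{H^s}\ge\tfrac12M\eta .
\]
The first bound uses that $S$ does not depend on $N$.

We return to the variable $u$, taking $\theta(0)=0$ in Case I. Since $\|z\|_{\ell^1}\le Cb\to0$, the bound (\ref{tame}) shows that $\Phi$ changes $H^s$ norms by a factor of at most $2$. The same is true of (\ref{bog}), and $|\alpha-\sqrt\rho|\le Cb^2$. In Case II the zero mode is $O(b)$, and removing it from $u(T)$ requires one more remark: by the $\ell^1$ version of (\ref{tame}) it is at most $Cb$, with $C$ that may depend on $M$, so we argue on the carriers directly.

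Let $z_S$ be the restriction of $z$ to $S$. Analyticity of $\Phi$, with $D\Phi(0)=\mathrm{Id}$, gives
\[
\|\Phi(z)-\Phi(z_S)-z_\Lambda\|_{\ell^1}\le Cba+Ca^2=o(1)\,a .
\]
By (\ref{tame}) with $s'=s+1$, the components of $\Phi(z_S)$ on $\Lambda$ are $O(bN^{-s-1})=o(1)\,a$. Thus $\Phi(z)$ and $z$ differ by $o(1)\,a$ on $\Lambda$, and the restriction of $\Phi(z(T))$ to $\Lambda$ has $H^s$ norm at least $M\eta/4$. This gives (\ref{gr}) in both cases. The bound in $\ell^1$ follows from $\|z\|_{\ell^1}\le Cb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By phase invariance and the substitution in Section 4.2, we may assume that $A\ge0$ and $n=0$. Let $0<\delta<1$ and $K>0$. Choose a non-excluded $\rho>0$ with $|\sqrt\rho-A|<\delta/3$. This is possible also when $A=0$, and it requires nothing of $\mathcal V$ beyond (\ref{beta}). Apply Theorem \ref{Tgr} with $\eta=\delta/24$, with $M>8K/\eta$, and with $N$ so large that $C_1b<\delta/3$.
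\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Again we may take $n=0$, since $M$ is arbitrary. Apply Theorem \ref{Tgr} with $128M$ in place of $M$. Put $\eta=\varepsilon/16$, and let $N$ be the least integer for which $C_1b\le\varepsilon/2$. Then $b\le\eta$, the integer $N$ is large for small $\varepsilon$, and $N\le C\varepsilon^{-2q/\beta}$. So (\ref{gr}) gives the two asserted inequalities, with $T\le C\varepsilon^{-2-4qs/\beta}$.
\end{proof}

\begin{remark}[scope]
Theorems \ref{T1} and \ref{T2} hold on $\T^d$ for every $d\ge2$: one restricts to solutions with Fourier support in $n+\Z^2\times\{0\}$. The argument gives arbitrarily large finite growth and does not produce an unbounded orbit. It also does not cover the finite-gap tori of \cite{GHHMP} with more than one frequency, for which the case $s>1$ would require a normal form of arbitrary order around the torus.
\end{remark}

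\begin{thebibliography}{99}

\bibitem{BF} A. Babin and A. Figotin, Wavepacket preservation under nonlinear evolution, Comm. Math. Phys. 278 (2008), 329--384.

\bibitem{BG} D. Bambusi and B. Gr\'ebert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006), 507--567.

\bibitem{BeG} J. Bernier and B. Gr\'ebert, Almost global existence for some nonlinear Schr\"odinger equations on $\T^d$ in low regularity, arXiv preprint (2022).

\bibitem{Bourgain} J. Bourgain, Problems in Hamiltonian PDE's, Geom. Funct. Anal., Special Volume (2000), 32--56.

\bibitem{Chen} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010), 39--113.

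\bibitem{EK} L. H. Eliasson and S. B. Kuksin, KAM for the nonlinear Schr\"odinger equation, Ann. of Math. 172 (2010), 371--435.

\bibitem{FGL} E. Faou, L. Gauckler and C. Lubich, Sobolev stability of plane wave solutions to the cubic nonlinear Schr\"odinger equation on a torus, Comm. Partial Differential Equations 38 (2013), 1123--1140.

\bibitem{Giuliani} F. Giuliani, Sobolev instability in the cubic NLS equation with convolution potentials on irrational tori, arXiv:2308.13468.

\bibitem{GS} F. Giuliani and R. Scandone, Energy cascade and Sobolev norms inflation for the quantum Euler equations on tori, arXiv:2410.21080.

\bibitem{Guardia} M. Guardia, Growth of Sobolev norms in the cubic nonlinear Schr\"odinger equation with a convolution potential, Comm. Math. Phys. 329 (2014), 405--434.

\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero and M. Procesi, Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite-gap tori for the 2D cubic NLS equation, J. Eur. Math. Soc. 25 (2023), 1497--1551.

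\bibitem{GHP} M. Guardia, E. Haus and M. Procesi, Growth of Sobolev norms for the analytic NLS on $\T^2$, Adv. Math. 301 (2016), 615--692.

\bibitem{GK} M. Guardia and V. Kaloshin, Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation, J. Eur. Math. Soc. 17 (2015), 71--149.

\bibitem{Hani} Z. Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

\bibitem{KP} S. Kuksin and J. P\"oschel, Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation, Ann. of Math. 143 (1996), 149--179.

\end{thebibliography}

\end{document}
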